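\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\epsilon}
\newcommand{\rd}{\partial}
\newcommand{\PV}{\operatorname{P.V.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\nrm}[1]{\left\Vert#1\right\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\calA}{\mathcal A}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
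\newcommand{\calM}{\mathcal M}
\newcommand{\calP}{\mathcal P}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calR}{\mathcal R}
\newcommand{\calU}{\mathcal U}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}

\begin{document}

\title{Self-similar folds and non-uniqueness for the stable Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that sharp-interface solutions of the Muskat problem are not determined by their initial data, even when the data are analytic and stable. The fluids have equal viscosities, and there is neither surface tension nor forcing. In two and in three dimensions, every inclined flat interface with the heavier fluid below, however small its slope, is the initial datum of infinitely many global self-similar solutions. For positive times their velocity is bounded and their interface is embedded and real analytic. It carries an overhanging fold, whose cross-section is born at a point and grows linearly in time. The proof rests on a new family of overhanging solitary waves, and on an identity showing that the linearized operator at such a wave is surjective.
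\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
The Muskat problem \cite{Muskat} governs the interface between two immiscible fluids that move under gravity in a porous medium. Its theory is organized around the Rayleigh--Taylor condition. If the heavier fluid lies below a graph, the equation for the graph is parabolic and has a well-developed Cauchy theory. The fluids, however, are under no obligation to remain separated by a graph. One may therefore ask whether a smooth stable configuration determines its future among all motions in which the fluids are separated by a smooth interface.

In this paper, we show that it does not. An inclined flat interface, which is a stationary solution, can spontaneously produce a self-similar fold. To our knowledge, this is the first example of non-uniqueness from stable data for solutions that are classical at all positive times. Along the way we construct unforced solitary waves on every inclined interface.

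We begin by stating the problem in the plane, which we identify with $\C$ through $z=x+iy$. A curve $\Sigma(t)$ separates the light fluid $\Omega_1(t)$ from the heavy fluid $\Omega_2(t)$. After normalizing the physical constants, the density is $\rho=-1$ in $\Omega_1(t)$ and $\rho=1$ in $\Omega_2(t)$, and
\begin{equation}\label{eq:IPM}
\rd_t\rho+u\cdot\nabla\rho=0,\qquad \nabla\cdot u=0,\qquad u=-\nabla P-(0,\rho).
\end{equation}
Given a slope $s\in\R$, we put
\[
\kappa=(1+s^2)^{-1/2},\qquad \mathbf e=\kappa(1+is),
\]
and we consider interfaces in the class of chord-arc curves
\[
\calU=\Big\{Z:\R\to\C\;:\;Z(r)-\mathbf e r\in H^3(\R),\quad \inf_{r\ne r'}\frac{|Z(r)-Z(r')|}{|r-r'|}>0\Big\}.
\]
The light fluid lies to the left of the curve, hence on top. We write $\tau=\tau_x+i\tau_y$ for the unit tangent, $n=i\tau$ for the normal and $\ell$ for arclength. With a bar denoting complex conjugation, the Biot--Savart law reads
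\begin{equation}\label{eq:BS}
\overline{u(z)}=\frac i\pi\PV\int_\R\frac{\Im Z'(r')}{z-Z(r')}\,dr'.
\end{equation}
This field is bounded. At infinity it tends to $\kappa s\mathbf e$ in $\Omega_1$ and to $-\kappa s\mathbf e$ in $\Omega_2$. Let $B[Z](r)$ be the principal value of \eqref{eq:BS} at $z=Z(r)$. The limits of $\bar u$ from $\Omega_1$ and $\Omega_2$ are $B+\tau_y\bar\tau$ and $B-\tau_y\bar\tau$. Thus \eqref{eq:IPM} holds when the curve moves with the normal velocity of the fluids, that is,
\begin{equation}\label{eq:Muskat}
\Im\Big(\rd_rZ\,\big(B[Z]-\overline{\rd_tZ}\big)\Big)=0.
\end{equation}
Up to the choice of parametrization, this is the contour equation of \cite{CG,CCFGL}. The line $y=sx$ is a stationary solution. Linearizing around it gives $\rd_t\eta+\kappa|\rd_r|\eta=0$ for the normal displacement $\eta$, so the line is stable.

\subsection{Previous works}
We recall only the results closest to ours.

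\medskip
\noindent\textbf{Well-posedness.}
C\'ordoba and Gancedo \cite{CG} proved local well-posedness for stable graphs in Sobolev spaces. The theory now reaches critical regularity; see Alazard and Q.-H. Nguyen \cite{AN} and Chen, Q.-H. Nguyen and Xu \cite{CNX}. Global results under conditions on the slope are due, among others, to Constantin, C\'ordoba, Gancedo and Strain \cite{CCGS}, Deng, Lei and Lin \cite{DLL}, Cameron \cite{Cameron}, and Xu, Cameron, Chen, Hu and Q.-H. Nguyen \cite{XCCHN}. The uniqueness statements in these works compare graphs with graphs.

\medskip
\noindent\textbf{Turning and non-uniqueness.}
Some large graphs turn over after a positive time \cite{CCFGL}. Weak solutions of \eqref{eq:IPM} are not unique, by the convex integration constructions of C\'ordoba, Faraco and Gancedo \cite{CFG} and Sz\'ekelyhidi \cite{Sz}. The closest precedent for our theorem is due to Castro, C\'ordoba and Faraco \cite[Section 7]{CCF}, who obtained mixing solutions from every inclined flat stable interface. F\"orster and Sz\'ekelyhidi \cite{FS} extended this to curved interfaces. In a mixing solution both fluids are present in every ball of an open region, so there is no interface and \eqref{eq:Muskat} plays no role.

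\medskip
\noindent\textbf{Self-similar solutions and traveling waves.}
Self-similar graphs were constructed by Garc\'ia-Ju\'arez, G\'omez-Serrano, H. Q. Nguyen and Pausader \cite{GGNP} from small corners, and by Na \cite{Na} from small circular cones in three dimensions. See also \cite{GGHP} for several corners and \cite{WY} for surface tension. These profiles are perturbations of solutions of the linearized equation, and they are flat when the datum is flat. Known traveling waves include the fingers of \cite{ST}, the bubbles of \cite{TS,BGG}, and the externally forced one-phase waves of \cite{NT}. For vortex sheets, Pullin \cite{Pullin} found numerically that a flat sheet can roll up self-similarly, which is a phenomenon of the same kind as the one proved here.

\subsection{Main results}
Since $B$ is invariant under translations and dilations of the curve, $\Sigma(t)=tX(\R)$ solves \eqref{eq:Muskat} exactly when
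\begin{equation}\label{eq:profile}
\Im\Big(X'\big(B[X]-\overline X\big)\Big)=0.
\end{equation}
If $X\in\calU$, the initial datum of this solution is the line $y=sx$.

\begin{maintheorem}\label{thmA}
Let $s\neq0$. There exist $Z_0\in\calU$, $v_\infty\in\R$ and $\eps_*>0$ such that, for every $\eps\in(0,\eps_*)$, equation \eqref{eq:profile} has a solution $X_\eps\in\calU$ whose image is real analytic and is not a graph over the $x$-axis. It has the form
\begin{equation}\label{eq:thmA}
X_\eps(\eps r-v_\infty)=-v_\infty\mathbf e+\eps\big(Z_0(r)+\eta_\eps(r)n(r)\big),\qquad \nrm{\eta_\eps}_{H^3}\lesssim\eps^{1/2},
\end{equation}
where $n$ is the normal of $Z_0$. In particular, the stable stationary interface $y=sx$ is the initial datum of infinitely many global self-similar solutions of \eqref{eq:IPM} which have bounded velocity and, for all $t>0$, an embedded real analytic interface. The same holds for every inclined plane in $\R^3$.
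\end{maintheorem}

The curve $Z_0$ is one of the following solitary waves.

\begin{maintheorem}\label{thmB}
Let $s>0$, let $b>0$ be sufficiently small, and put $v_\infty=\kappa(s-2b)$. There is a real analytic curve $Z_0\in\calU$ such that $Z_0(r)-v_\infty\mathbf e\,t$ solves \eqref{eq:Muskat}. It satisfies $Z_0(r)=\mathbf e r+O(1/r)$ at infinity, $\tau_y>0$ everywhere, and $\tau_x<0$ on some arc.
\end{maintheorem}

\begin{remark}
The condition $s\ne0$ in Theorem \ref{thmA} is necessary. Let $s=0$ and let $X\in\calU$ solve \eqref{eq:profile}. By \eqref{eq:BS}, $u$ is the gradient in each phase of a decaying potential, and the two potentials differ by $2y$ on the curve. Green's formula and $u\cdot n\,d\ell=y\,dx-x\,dy$ give
\[
\int_{\R^2}|u|^2=-2\int_X y\,(y\,dx-x\,dy)=-3\int_Xy^2\,dx=-3\int_{\R^2}|y|\,|\rho+\operatorname{sgn}y|.
\]
Hence $X$ is the horizontal line.
\end{remark}

\medskip
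\noindent\textbf{Interpretation of the result.}
At time $t$ the interface has a Z-shaped fold of size comparable to $\eps t$, which slides downhill a little more slowly than the heavy fluid. The whole interface lies within distance $C\eps t$ of the initial line. As $t\to0$ it converges to the line uniformly, and in $C^1$ away from the origin, while its chord-arc constant stays fixed. By translation invariance, the fold can be released at any point and at any time.

The Rayleigh--Taylor condition fails on the underside of the fold, and this cannot be avoided. For a graph $y=sx+g(t,x)$, put $D=(g(x)-g(x'))/(x-x')$. Then $\pi\rd_tg=\rd_x\int(\arctan(s+D)-\arctan s)\,dx'$, and the computation of the $L^2$ law in \cite{CCGS}, based on $\rd_xg=D+(x-x')\rd_xD$, gives
\[
\frac d{dt}\nrm g_{L^2}^2=-\frac2\pi\iint\int_0^{D}\frac{\lambda\,d\lambda}{1+(s+\lambda)^2}\,dx\,dx'\le0.
\]
So the line is the only solution among graphs with $g\in C((0,T];H^3)$ and $g(t)\to0$ in $L^2$. Theorem \ref{thmA} shows that the graph hypothesis in such a uniqueness statement cannot be replaced by analyticity for $t>0$ together with uniform bounds on the velocity and the chord-arc constant. We make no claim about curved initial data, or about the stability of the folds.

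\medskip
\noindent\textbf{Challenges and ideas of the proof.}
A fold is a large perturbation of the line in the Lipschitz norm, however small its size, and the evolution near it is ill-posed. We therefore work only with stationary equations. Magnifying \eqref{eq:profile} by $1/\eps$ around the point $-v_\infty\mathbf e$ gives
\begin{equation}\label{eq:scaled}
\calM(Z)=\eps\Im(\overline ZZ'),\qquad \calM(Z):=\Im\Big(Z'\big(B[Z]+v_\infty\bar{\mathbf e}\big)\Big).
\end{equation}
For $\eps=0$ this is the equation of a traveling wave.

To find the wave, we note that in its frame the two complex potentials are conformal maps onto half-planes. Darcy's law says that their boundary values $p$ and $q$, suitably normalized, satisfy $p+q=y$. A change of unknowns, which in seepage theory goes under the name of Zhukovsky's function \cite{PK}, turns this into a symmetric condition: $p$ is the conformal parameter of the curve $(x,q)$, and $q$ is that of the curve $(x,p)$. When $b$ is small, $q$ is small and the two conditions almost decouple. The limiting interface is the line with a horizontal slit of light fluid cut into the heavy fluid. We open the slit by Schauder's fixed point theorem.

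To make the wave grow, we must solve the linearized equation with an arbitrary right-hand side. The wave is not explicit and its Rayleigh--Taylor coefficient $\tau_x$ changes sign. The key observation is a Rellich-type identity, in which the multiplier is the pressure gradient of the wave in its own frame. It shows that any element $m$ of the cokernel satisfies
\[
\int\tau_y\,(v^2+\tau_x^2)\,m^2\,d\ell=0,
\]
where $v$ is the mean tangential velocity. The relevant sign is thus that of $\tau_y$, which is positive.

Finally, the right-hand side of \eqref{eq:scaled} is not small at distances beyond $1/\eps$. There the interface is almost flat and stable, and we invert the linear self-similar operator by an ordinary differential equation in the Fourier variable, as in \cite{GGNP,Na}.

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects facts on Cauchy integrals and conformal maps. In Subsection \ref{sec:wave} we deduce Theorem \ref{thmB} from Proposition \ref{prop:pair}, a statement about two holomorphic functions. Subsection \ref{sec:linear} treats the linearized equations, and Subsection \ref{sec:fixed} proves Theorem \ref{thmA}. Proposition \ref{prop:pair} is proved in Subsection \ref{sec:pair}.

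\section{Preliminaries}\label{sec:prelim}
We write $A\lesssim B$ for $A\le CB$, and $\brk r=(1+r^2)^{1/2}$. The upper and lower half-planes are $\C_\pm$, and $H\phi(r)=\frac1\pi\PV\int\frac{\phi(r')}{r-r'}dr'$ is the Hilbert transform. For $Z\in\calU$ we set
\[
\calC_Z\phi(r)=\PV\int_\R\frac{\phi(r')}{Z(r)-Z(r')}\,dr'.
\]
This operator is bounded on $L^2$, with a norm controlled by the bi-Lipschitz constants of $Z$ \cite{CMM,David}.

\begin{lemma}\label{lem:cauchy}
The maps $B$ and $\calM$ are smooth from $\calU$, an open subset of $\mathbf e r+H^3$, to $H^2$. Moreover,
\begin{equation}\label{eq:variation}
D\calM(Z)\zeta=\rd_r\big(\calP(Z)\zeta\big),\qquad
\calP(Z)\zeta:=\Im\big(\zeta(B[Z]+v_\infty\bar{\mathbf e})\big)+\frac1\pi\Re\,\calC_Z\big(\Im(\overline{Z'}\zeta)\big).
\end{equation}
\end{lemma}
\begin{proof}
As an operator on $L^2$, $\calC_Z$ is locally bounded and weakly holomorphic in $Z$, hence holomorphic. Integration by parts gives
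\begin{equation}\label{eq:ibp}
(\calC_Z\phi)'=Z'\,\calC_Z\big((\phi/Z')'\big),
\end{equation}
so the same is true on $H^1$ and then on $H^2$. Since $\calC_ZZ'=0$, we have $B[Z]=\frac i\pi\calC_Z(\Im Z'-\kappa s\bar{\mathbf e}Z')$, and the density here belongs to $H^2$. This proves smoothness. The variation of $Z'B[Z]$ in the direction $\zeta$ is
\[
\frac i\pi\rd_r\int\frac{\zeta(r)-\zeta(r')}{Z(r)-Z(r')}\Im Z'(r')\,dr'+\frac i\pi Z'\calC_Z(\Im\zeta')
=\rd_r\Big(\zeta B[Z]+\frac i\pi\calC_Z\big(Z'\Im\zeta-\zeta\Im Z'\big)\Big),
\]
by \eqref{eq:ibp}. As $Z'\Im\zeta-\zeta\Im Z'=\Im(\overline{Z'}\zeta)$, we obtain \eqref{eq:variation}.
\end{proof}

Next we normalize conformal maps at infinity. Boundary curves may contain slits, whose two sides are counted separately.

\begin{lemma}\label{lem:conformal}
Let $1\le|\lambda|\lesssim1$ and $0<\delta\lesssim1$. Let $D$ be a simply connected domain bounded by a curve through infinity on which $|\Im(z/\lambda)|\le\delta(1+|z|)^{1/2}$. Suppose that $i\lambda R\in D$ and $-i\lambda R\notin D$ for large $R$. Then there is a conformal map $W:D\to\C_+$, unique up to a real additive constant, such that
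\[
|\Im(W(z)-z/\lambda)|\lesssim\delta(1+|z|)^{1/2}\quad\text{in }D.
\]
The analogous statement holds for a domain on the other side, with $\C_-$ in place of $\C_+$.
\end{lemma}
\begin{proof}
For $C$ large and $\gamma\in\{1/2,3/4\}$, the harmonic function $\Re\,(C-iz/\lambda)^\gamma$ is comparable to $(1+|z|)^\gamma$ in $D$. With the first as a barrier, we find a harmonic function $h=O(\delta(1+|z|)^{1/2})$ equal to $-\Im(z/\lambda)$ on $\rd D$. The second barrier and the maximum principle show that $\Im(z/\lambda)+h$ is positive. It vanishes on $\rd D$, so it is the imaginary part of a Riemann map fixing infinity. Two such maps differ by a real affine map, whose slope is fixed by the asymptotics.
\end{proof}

We shall also use the following classical estimates for a harmonic function $h$; see \cite{GT,GM}.
\begin{itemize}
\item \emph{Schauder's estimate.} Near a $C^{1,1/2}$ boundary arc, the $C^{1,1/2}$ norm of $h$ is controlled by $\sup|h|$ and the $C^{1,1/2}$ norm of its boundary values. Applied to a difference after flattening, this shows that if the arcs converge in $C^{1,1/2}$ to a segment and the functions vanish on them, then uniform convergence implies convergence in $C^{1,1/2}$.
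\item \emph{Beurling's estimate.} If $h$ is bounded by $1$ and vanishes on the boundary, in the part of a simply connected domain lying in a unit disc centered on the boundary, then $|h|\lesssim\operatorname{dist}(\cdot,\rd D)^{1/2}$ in the concentric disc of half the radius.
\item \emph{Decay in a channel.} If $|h|\le1$ in a subdomain of a half-strip of width $b$, and $h$ vanishes on the boundary except at the entrance, then $|h|\lesssim e^{-\pi x/b}$ at depth $x$.
\end{itemize}
Finally, for real $f$ supported in a fixed bounded interval, the Schwarz integrals
\[
S_\pm f(w)=\pm\frac1\pi\int_\R\frac{f(w')}{w'-w}\,dw',\qquad w\in\C_\pm,
\]
satisfy $\Im S_\pm f=f$ on $\R$ and $\nrm{S_\pm f}_{C^{1,1/2}}\lesssim\nrm f_{C^{1,1/2}}$. They are holomorphic off the support of $f$, vanish at infinity, and commute with dilations.

\section{Proof of the main results}
By the reflection $x\mapsto-x$, we may assume $s>0$.

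\subsection{The traveling fold}\label{sec:wave}
The following proposition is proved in Subsection \ref{sec:pair}.

\begin{proposition}\label{prop:pair}
Let $a\in[s/2,s]$ and let $b>0$ be small, depending only on $s$. There exist holomorphic functions $G_1$ on $\C_+$ and $G_2$ on $\C_-$, continuous up to $\R$, and a regular $C^{1,1/2}$ curve $\gamma\subset\R^3$ with the following properties.
\begin{enumerate}
\item The coordinates $p$ and $q$ both increase strictly from $-\infty$ to $\infty$ along $\gamma$, and
\[
G_1(p)=x+iq,\qquad G_2(q)=x+ip\qquad\text{for }(x,p,q)\in\gamma.
\]
\item $G_1'\to(1+ib)/a$ and $G_2'\to(1+ia)/b$ at infinity, uniformly up to $\R$.
\item $dx<0$ on some arc of $\gamma$, and $dp\neq dq$ wherever $dx=0$.
\end{enumerate}
\end{proposition}

Theorem \ref{thmB} is contained in the next lemma.

\begin{lemma}\label{lem:wave}
Let $b$ be small and $v_\infty=\kappa(s-2b)$. There is $Z_0\in\calU$ with $\calM(Z_0)=0$, and with $\tau_x<0$ on some arc, such that $Z_0(r)-\mathbf e r$ is real analytic on $\R\cup\{\infty\}$ and vanishes at $\infty$. The restrictions $U_j$ of $\bar u+v_\infty\bar{\mathbf e}$ to $\Omega_j$ are bounded holomorphic functions, with boundary values
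\begin{equation}\label{eq:traces}
U_1=(v+\tau_y)\bar\tau,\qquad U_2=(v-\tau_y)\bar\tau.
\end{equation}
Here $v$ is real valued and analytic on $\R\cup\{\infty\}$, $v(\infty)=v_\infty$, and
\begin{equation}\label{eq:signs}
\tau_y>0,\qquad \mu:=v+i\tau_x\ne0\qquad\text{on }\R\cup\{\infty\}.
\end{equation}
\end{lemma}
\begin{proof}
Apply Proposition \ref{prop:pair} with $a=s-b$, and let
\[
\Gamma=\{x+i(p+q):(x,p,q)\in\gamma\}.
\]
This is a regular $C^{1,1/2}$ curve, and it is simple because $y=p+q$ increases strictly. The functions $\Phi_j(w)=G_j(w)+iw$ map $\R$ homeomorphically onto $\Gamma$, and at infinity $\Phi_1'\to(1+is)/a$ and $\Phi_2'\to(1+is)/b$. By the argument principle, they map $\C_+$ and $\C_-$ conformally onto the two sides $\Omega_1$ and $\Omega_2$ of $\Gamma$. By Kellogg's theorem \cite{GM}, $\Phi_j'$ is continuous and nonzero up to $\R$. Hence $dp/d\ell$ and $dq/d\ell$ are positive, and so is their sum $\tau_y$.

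To prove analyticity, consider the holomorphic functions
\[
F(w)=G_1(w)-iw,\qquad K(w)=\overline{G_2(\bar w)}+iw,\qquad w\in\C_+.
\]
On $\gamma$ we have $F(p)=x+i(q-p)=K(q)$. By (3), $F'$ and $K'$ do not vanish on $\R$. Near corresponding boundary points, $F$ and $K$ therefore map $\C_+$ conformally onto the same side of the same $C^1$ arc. The function $K^{-1}\circ F$ has the real boundary values $q(p)$, so $q(p)$ extends holomorphically by Schwarz reflection. Then $G_1(w)-iq(w)$ is real on $\R$, and $G_1$ extends as well. By (2), $F'$ and $K'$ have nonzero limits at infinity, so the same argument applies there and shows that $q(w)$ and $G_1(w)$ are meromorphic at infinity with simple poles. After a translation of $\Gamma$ and a dilation of the parameter, $\Phi_1|_\R$ is a curve $Z_0\in\calU$ of the required form.

Put $U_1=2(\Phi_1^{-1})'$ and $U_2=-2(\Phi_2^{-1})'$. These functions are bounded and satisfy \eqref{eq:traces} with $v=d(p-q)/d\ell$. At infinity they tend to $2a\kappa\bar{\mathbf e}$ and $-2b\kappa\bar{\mathbf e}$. Their jump across $\Gamma$ is that of $\bar u$ in \eqref{eq:BS}, so Liouville's theorem gives $U_j=\bar u+\kappa(a-b)\bar{\mathbf e}$. Thus $B[Z_0]+v_\infty\bar{\mathbf e}=v\bar\tau$, and $\calM(Z_0)=0$. The assertions about $\tau_x$ and $\mu$ follow from (3).
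\end{proof}

\subsection{Analysis of the linearized equations}\label{sec:linear}
In this subsection and the next, $b$ and $Z_0$ are fixed, and $\tau$, $n$, $\ell$ refer to $Z_0$ unless stated otherwise.

\subsubsection{Linearization at the fold}
For real $\eta$, formula \eqref{eq:variation} gives
\[
\calL\eta:=\calP(Z_0)(\eta n)=v\eta+T\eta,\qquad T\eta=\frac1\pi\Re\,\calC_{Z_0}(|Z_0'|\eta).
\]

\begin{lemma}\label{lem:onto}
We have $\calL=v+\tau_xH+\calK$, where $\calK$ is compact from $L^2$ to $H^k$ for every $k$. The operator $\calL:H^3\to H^3$ is surjective.
\end{lemma}
\begin{proof}
If $A$ is analytic on $\R\cup\{\infty\}$, then $(A(r)-A(r'))/(r-r')$ and all its derivatives are $O(\brk r^{-1}\brk{r'}^{-1})$, as one sees in the variable $1/(r+i)$. An operator with such a kernel is compact from $L^2$ to every $H^k$; call it negligible. In particular $[H,A]$ is negligible. Since
\[
\frac{|Z_0'(r')|}{Z_0(r)-Z_0(r')}=\bar\tau(r')\Big(\frac1{r-r'}-\rd_{r'}\log\frac{Z_0(r)-Z_0(r')}{r-r'}\Big),
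\]
the operator $T-\tau_xH$ is negligible too. By \eqref{eq:signs} and $H^2=-1$, the operator $|\mu|^{-2}(v-\tau_xH)$ inverts $\calL$ on both sides up to compact smoothing errors. Hence $\calL$ has closed range in $L^2$, and $\eta\in L^2$, $\calL\eta\in H^3$ imply $\eta\in H^3$. It remains to show that the adjoint of $\calL$ in $L^2(d\ell)$ is injective.

The operator $T$ is antisymmetric in $L^2(d\ell)$, so we suppose that $m\in L^2$ is real and $Tm=vm$. Let
\[
\Psi(z)=\frac1\pi\int\frac{m\,d\ell}{z-Z_0}.
\]
This function belongs to the Hardy--Smirnov space $E^2$ of each of $\Omega_1$ and $\Omega_2$. By Plemelj's formulas, its boundary values are $\Psi_1=\Psi_0-J$ and $\Psi_2=\Psi_0+J$, where
\[
J=im\bar\tau=(\tau_y+i\tau_x)m,\qquad \Psi_0=Tm+ig=vm+ig
\]
for some real $g\in L^2$. By \eqref{eq:traces},
\[
(U_1+i)\tau=\mu,\qquad (U_2-i)\tau=\bar\mu.
\]
Cauchy's theorem, applied to $(U_1+i)\Psi^2\in E^1(\Omega_1)$ and to $(U_2-i)\Psi^2\in E^1(\Omega_2)$, therefore gives
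\[
\int\mu\Psi_1^2\,d\ell=0=\int\bar\mu\Psi_2^2\,d\ell.
\]
On the other hand, pointwise,
\begin{align*}
\Re\big(\mu\Psi_1^2-\bar\mu\Psi_2^2\big)&=\Re\big(2i\tau_x(\Psi_0^2+J^2)-4v\Psi_0J\big)\\
&=-4\tau_x\big(vmg+\tau_x\tau_ym^2\big)-4v\big(v\tau_ym^2-\tau_xmg\big)=-4\tau_y|\mu|^2m^2.
\end{align*}
Integrating and using \eqref{eq:signs}, we conclude that $m=0$.
\end{proof}

\subsubsection{Linearization at the flat interface}
We define
\[
\calL_\infty=v_\infty+\kappa H,\qquad \calR_0=\calL_\infty^{-1},\qquad \calA_\eps=\rd_r\calL_\infty+\eps(1-r\rd_r),
\]
and we let $\calY$ be the space of real functions with finite norm $\nrm g_\calY=\nrm g_{H^2}+\nrm{\hat g}_{L^\infty}$.

\begin{lemma}\label{lem:flat}
Let $0<\eps\le1$. The operator $\calA_\eps$ is injective on $L^2$, and its range contains $\calY$ and $\rd_rH^3$. With $\calR_\eps=\calA_\eps^{-1}\rd_r$, we have
\begin{equation}\label{eq:flat}
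\nrm{\calR_\eps f}_{H^3}\lesssim\nrm f_{H^3},\qquad \nrm{\eps\calA_\eps^{-1}g}_{H^3}\lesssim\eps^{1/2}\nrm g_\calY,
\end{equation}
and
\begin{equation}\label{eq:normconv}
\nrm{(\calR_\eps-\calR_0)(\calL-\calL_\infty)}_{H^3\to H^3}\to0\qquad\text{as }\eps\to0.
\end{equation}
\end{lemma}
\begin{proof}
Since the functions are real, it suffices to consider frequencies $\xi>0$. With $\lambda=\kappa+iv_\infty$, the equation $\calA_\eps\eta=g$ reads $(\lambda\xi+2\eps+\eps\xi\rd_\xi)\hat\eta=\hat g$. The homogeneous solution $\xi^{-2}e^{-\lambda\xi/\eps}$ is not in $L^2$, which gives injectivity. A particular solution is
\[
\hat\eta(\xi)=\frac1{\eps\xi^2}\int_0^\xi e^{-\lambda(\xi-\xi')/\eps}\,\xi'\hat g(\xi')\,d\xi'.
\]
For $g\in L^2$ we have $\xi\hat\eta\to0$ as $\xi\to0$, so no Dirac mass arises at the origin. Let $k_\eps(\xi)=\eps^{-1}e^{-\kappa|\xi|/\eps}$, and note that $\nrm{\brk\xi^3k_\eps}_{L^1}\lesssim1$. If $g=f'$, then $|\hat\eta|\le k_\eps*|\hat f|$, and Young's inequality gives the first bound in \eqref{eq:flat}. In general,
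\[
|\hat\eta|\le\xi^{-1}\,k_\eps*|\hat g|,\qquad |\hat\eta|\lesssim\min(\eps^{-1},\xi^{-1})\nrm{\hat g}_{L^\infty}.
\]
Using the former for $\xi\ge1$ and the latter for $\xi\le1$ gives the second bound.

Let $\chi\in C_c^\infty(-1,1)$ equal $1$ near $0$. By Lemma \ref{lem:onto}, $\calL-\calL_\infty=(v-v_\infty)+(\tau_x-\kappa)H+\calK$. Hence the norm of $(1-\chi(r/M))(\calL-\calL_\infty)$ on $H^3$ tends to $0$ as $M\to\infty$. If $f\in H^3$ is supported in $[-M,M]$, then, because $\calR_0$ commutes with dilations,
\[
(\calR_\eps-\calR_0)f=-\eps\calA_\eps^{-1}\calR_0(f-rf'),\qquad \nrm{\calR_0(f-rf')}_\calY\le C_M\nrm f_{H^3}.
\]
Together with \eqref{eq:flat}, these two facts prove \eqref{eq:normconv}.
\end{proof}

\subsection{Fixed point formulation}\label{sec:fixed}
We prove Theorem \ref{thmA} by solving \eqref{eq:scaled} for $Z=Z_0+\eta n$, with $\eta$ small in $H^3$.

\medskip
\textbf{Step 1.} We rewrite the left-hand side. Define
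\[
\calF(\eta)=\int_0^1\calP(Z_0+\theta\eta n)(\eta n)\,d\theta.
\]
By Lemma \ref{lem:cauchy}, $\calF$ is smooth with values in $L^2$, and $\rd_r\calF(\eta)=\calM(Z_0+\eta n)$ is smooth with values in $H^2$. Thus $\calF$ is a smooth map from a ball of $H^3$ to $H^3$, with $\calF(0)=0$ and $D\calF(0)=\calL$.

\medskip
\textbf{Step 2.} We rewrite the right-hand side as $\Im(\overline ZZ')=r\eta'-\eta+\calD(\eta)$, where
\[
\calD(\eta)=\Im(\overline{Z_0}Z_0')+\big(\Re(\overline{Z_0}\tau)-r\big)\eta'+\big(1-|Z_0'|+\Im(\overline{Z_0}n')\big)\eta+\Im(\bar nn')\,\eta^2.
\]
By Lemma \ref{lem:wave}, the four coefficients are analytic on $\R\cup\{\infty\}$ and vanish at infinity. The last three terms therefore lie in $H^2\cap L^1$. The first is a multiple of $r/(1+r^2)$ plus a function in $H^2\cap L^1$, so its Fourier transform is bounded as well. Hence $\calD$ is a continuous quadratic polynomial from $H^3$ to $\calY$.

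\medskip
\textbf{Step 3.} Equation \eqref{eq:scaled} now reads $\calA_\eps\eta+\rd_r(\calF(\eta)-\calL_\infty\eta)-\eps\calD(\eta)=0$. It holds provided that
\[
\calG_\eps(\eta):=\eta+\calR_\eps\big(\calF(\eta)-\calL_\infty\eta\big)-\eps\calA_\eps^{-1}\calD(\eta)=0.
\]
By Lemma \ref{lem:flat}, the second derivative of $\calG_\eps$ is bounded on a fixed ball of $H^3$ uniformly in $\eps$, and
\[
\nrm{\calG_\eps(0)}_{H^3}\lesssim\eps^{1/2},\qquad D\calG_\eps(0)\to I+\calR_0(\calL-\calL_\infty)=\calR_0\calL\quad\text{in operator norm}.
\]
By Lemma \ref{lem:onto}, $\calR_0\calL$ has a bounded right inverse $\calQ$. For $C$ large and $\eps$ small, the map $f\mapsto f-\calG_\eps(\calQ f)$ is a contraction of the ball of radius $C\eps^{1/2}$ in $H^3$. Its fixed point gives a solution $\eta_\eps=\calQ f$ with $\nrm{\eta_\eps}_{H^3}\lesssim\eps^{1/2}$.

\medskip
\textbf{Step 4.} We show that the image of $Z=Z_0+\eta_\eps n$ is analytic, by the method of \cite{KNS}. In this step $\tau$ and $n$ refer to $Z$. The curve is of class $C^{2,1/2}$. In $\Omega_j$ we have $u+v_\infty\mathbf e-\eps z=\nabla Q_j$, where $Q_j$ is $C^{2,1/2}$ up to the curve by the Plemelj--Privalov theorem, and
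\[
\Delta Q_j=-2\eps\quad\text{in }\Omega_j,\qquad \rd_nQ_1=\rd_nQ_2=0,\quad Q_1-Q_2=2y\quad\text{on the curve}.
\]
Near a given point, write the curve as the graph of a function $h(\sigma)$ over its tangent line. Extend $h$ harmonically to a half-disc $\{\vartheta>0\}$ with $\nabla h(0)=0$, and pull back $Q_1$ and $Q_2$ by $(\sigma,\vartheta)\mapsto(\sigma,\pm\vartheta+h)$. This gives a second order system for $(Q_1,Q_2,h)$ on the half-disc, with analytic equations and boundary conditions. At the origin, the principal part of its linearization consists of three Laplace equations and the boundary conditions
\[
\rd_\vartheta\dot Q_1=(\rd_\tau Q_1)\,\rd_\sigma\dot h,\qquad -\rd_\vartheta\dot Q_2=(\rd_\tau Q_2)\,\rd_\sigma\dot h,\qquad \dot Q_1-\dot Q_2=2\tau_x\dot h.
\]
For solutions proportional to $e^{ik\sigma-|k|\vartheta}$ these imply $(\tau_x+iV\operatorname{sgn}k)\dot h=0$, where $V=\frac12\rd_\tau(Q_1+Q_2)$. So the complementing condition holds wherever $(\tau_x,V)\ne(0,0)$. For small $\eps$ this is the case everywhere. Indeed, $\tau_x>0$ outside a fixed bounded interval of parameters, and on that interval $V+i\tau_x$ converges uniformly to $\mu$. A $C^{2,1/2}$ solution of an analytic elliptic system with complementing analytic boundary conditions is analytic up to the boundary \cite[Sections 6.7--6.8]{Morrey}. Hence $h$ is analytic.

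\medskip
\textbf{Step 5.} Define $X_\eps$ by \eqref{eq:thmA}. Then $X_\eps\in\calU$, and \eqref{eq:scaled} becomes \eqref{eq:profile}. Since $\eta_\eps\to0$ in $C^1$, we still have $\tau_x<0$ on some arc. The interface $tX_\eps(\R)$ and the velocity \eqref{eq:BS} solve \eqref{eq:IPM} for $t>0$. The velocity is a bounded function of $z/t$, and the density converges in $L^1_{loc}$ as $t\to0$ to that of the line $y=sx$. The maximal distance from $X_\eps(\R)$ to this line is comparable to $\eps$, so infinitely many of the solutions are distinct. Extending them independently of a second horizontal variable, and rotating about the vertical axis, gives the statement in $\R^3$. \qed

\subsection{Construction of the conformal maps}\label{sec:pair}
Here we prove Proposition \ref{prop:pair}. All constants and limits as $b\to0$ are uniform in $a\in[s/2,s]$.

The plan is to start from a curve $(x,p)$, to compute its conformal parameter $q$ from below, and then to compute a new $p$ as the conformal parameter of $(x,q)$ from above. Each of these curves has one extremely sharp tip. We replace that tip by an exact slit and restore its thickness by a Schwarz integral.

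\subsubsection{The model maps and the set $\calX$}
Let $G_0$ be the conformal map of $\C_-$ onto $D_0=\{y<ax\}\setminus[0,1]$ with $G_0(0)=1$ and $G_0(w)\sim(1+ia)w$. Let $w_-<0<w_+$ be the two preimages of $0$. Then $G_0$ is real on $[w_-,w_+]$, with $G_0'>0$ on $(w_-,0)$ and $G_0'<0$ on $(0,w_+)$. Put $d=w_+-w_-$ and $w_*=ad/\pi$. The Schwarz--Christoffel map
\[
G_*(w)=\frac wa-\frac d\pi\Big(1+\log\frac w{w_*}\Big)+iw_+
\]
takes $\C_+$ onto $D_*=\{y>w_-\}\setminus\{x\ge0,\ y=w_+\}$. It sends $w_*$ to the tip $iw_+$, and $0$ to the end of the half-strip.

Consider the two arcs $w\mapsto b(\Re G_*(w)+iw)$, for $w<0$ and for $w>0$. As $w\to0^\pm$, they approach the positive real axis at the rate $e^{-\pi x/(bd)}$. On these two ends we multiply the ordinate by a fixed cutoff in $x$, equal to $1$ for $x\le1/4$ and to $0$ for $x\ge1/2$, and we join the ends at $x=1$. The resulting \emph{reference curve} $\Lambda_*$ has three sheets. On sheet I, $x$ runs from $-\infty$ to the right tip $1$. On sheet II, it returns to the left tip $ibw_*$. On sheet III, it runs from $0$ to $\infty$. We call the parts of I and II over $x\ge b$ the \emph{channel}, and we use the same names for the other curves below. Set
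\[
\varrho=b+|x|,\qquad \omega=b\ \text{ on the channel},\qquad \omega=(b\varrho)^{1/2}\ \text{ elsewhere}.
\]
For a function on a curve, $f=O_\varrho(\phi)$ means that $|f|+\varrho|f'|+\varrho^{3/2}[f']_{1/2}\le C\phi$ at each point. Derivatives are taken in arclength, and the H\"older seminorm on an arc of length $\varrho/10$ around the point.

We fix two smooth cutoffs with values in $[0,1]$. The function $\chi_1$ is supported in $\{|w-w_*|<w_*/2\}$ and equals $1$ exactly on $\{|w-w_*|\le w_*/4\}$. The function $\chi_2$ is supported in the interior of
\[
I_0=\{w\in[w_-,w_+]:G_0(w)\ge1/3\}
\]
and equals $1$ exactly where $G_0\ge1/2$. We also fix a unit vector field $N$ transversal to $\Lambda_*$. It is vertical except on a short arc around the left tip, contained in $\{x<b\}$, where it is a smooth function of $z/b$.

Let $\calX$ be the set of pairs $(\Lambda,\beta)$ of the following form.
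\begin{itemize}
\item $\Lambda=\{z+\zeta(z)N(z):z\in\Lambda_*\}$, where $\zeta$ is real and $\zeta=O_\varrho(\omega)$ with constant $C=\delta_0$. In the channel, the ordinate of $\Lambda$ is nonpositive on sheet I, nonnegative on sheet II, and zero for $x\ge3/4$.
\item $\beta$ is a real function supported in $bI_0$, with $\nrm{\beta(b\,\cdot)}_{C^{1,1/2}}\le b^{10}$.
\end{itemize}
We choose $\delta_0$ small, independently of $b$. Then sheets II and III of $\Lambda$ meet only at the left tip, and the domain below $\Lambda$ is simply connected. Moreover, the set $\Lambda\cap\{|y/b-w_*|\le w_*/2\}$ is a single arc on which $y$ is a regular parameter, and outside $\{|y/b-w_*|<w_*/32\}$ the sheets are uniformly Lipschitz graphs over $x$. In the variables $(\zeta,\beta)$, the set $\calX$ is convex, and compact for local $C^1$ convergence. All estimates below are uniform on $\calX$.

\subsubsection{The heavy fluid}
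Let $(\Lambda,\beta)\in\calX$. Let $W$ be the map of Lemma \ref{lem:conformal} from the domain below $\Lambda$ onto $\C_-$, with $\lambda=1+ia$ and $W(1)=0$. Define
\[
\tilde G_2(w)=W^{-1}(w/b),\qquad G_2=\tilde G_2+S_-\beta,\qquad \gamma_2=\{(x,p,q):x+ip=G_2(q),\ q\in\R\}.
\]
Let $\Lambda^\circ$ be $\Lambda$ without the part $x>0.99$ of the channel. Near each point of $\Lambda^\circ$, and at a scale comparable to $\varrho$, the domain is one side of a uniformly $C^{1,1/2}$ arc. For $\varrho\lesssim1$, Beurling's estimate gives $\Im W=O(\varrho^{1/2})$ there. For large $\varrho$, Lemma \ref{lem:conformal} gives $\Im(W-z/\lambda)=O(\varrho^{1/2})$. In both cases Schauder's estimate yields $W'=1/\lambda+O(\varrho^{-1/2})$, with the corresponding H\"older bound. Since $q=bW$ on $\Lambda$, integration gives
\begin{equation}\label{eq:q}
q=q_\pm+bx+O_\varrho(b\varrho^{1/2})\qquad\text{on }\Lambda^\circ.
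\end{equation}
Here $q_-$ is the value of $q$ at $x=0$ on sheet I, and it is used on that sheet. On sheets II and III we use $q_+$, the value of $q$ at the point of ordinate $bw_*$.

As $b\to0$ the domains converge to $D_0$. The bound on $W'$ is integrable at the origin, and near the right tip $\Lambda$ is a fixed straight slit, across which we can reflect. The maps $W$ are therefore equicontinuous up to the boundary, and by the uniqueness in Lemma \ref{lem:conformal} they converge to $G_0^{-1}$. With Schauder's estimate away from the tip, we obtain
\begin{equation}\label{eq:G0}
q_\pm/b\to w_\pm,\qquad \tilde G_2(b\,\cdot)\to G_0\quad\text{in }C^{1,1/2}(I_0).
\end{equation}
The correction $S_-\beta$ is of size $b^{10}$, so \eqref{eq:q} and \eqref{eq:G0} hold for $\gamma_2$ and $G_2$ too.

\subsubsection{The light fluid}
Near the left tip of $\gamma_2$, $q$ is a function of $p$. We put
\[
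\alpha(p)=\chi_1(p/b)(q-q_+),\qquad\text{so that}\qquad \nrm{\alpha(b\,\cdot)}_{C^{1,1/2}}\lesssim b^{3/2}
\]
by \eqref{eq:q}. Consider the curve
\begin{equation}\label{eq:Lambda'}
\{x+iq-S_+\alpha(p):(x,p,q)\in\gamma_2\}.
\end{equation}
Its ordinate is $q_++(1-\chi_1(p/b))(q-q_+)$. The arc on which $\chi_1(p/b)=1$ is thus horizontal, and its endpoints have positive abscissas comparable to $b$. We replace this arc by the horizontal path that goes from its first endpoint to $iq_+$ and back to its last endpoint. We call the resulting curve $\Lambda'$.

Away from the right tip we have $S_+\alpha(p)=O_\varrho(b^{3/2})$ along $\gamma_2$. So there the three sheets of $\Lambda'$ are graphs
\begin{equation}\label{eq:sheets}
y=q_\pm+bx+O_\varrho(b\varrho^{1/2}).
\end{equation}
Because $q$ increases along $\gamma_2$, sheet I lies below sheet II, and the line $y=q_+$ lies weakly between II and III. By \eqref{eq:G0}, the part of $\Lambda'$ with $y\in bI_0$ is a graph $x=f(y/b)$, where $f\to G_0$ in $C^{1,1/2}(I_0)$.

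Let $D'$ be the domain above $\Lambda'$. Lemma \ref{lem:conformal}, with $\lambda=1+ib$ and $\delta\lesssim b$, gives a conformal map $\tilde G_1:\C_+\to D'$ such that
\begin{equation}\label{eq:ImW}
\Im\tilde G_1^{-1}(z)=a\Im\frac z{1+ib}+O\big(b(1+|z|)^{1/2}\big).
\end{equation}
We normalize it so that $\tilde G_1(0)$ is the point of $\Lambda'$ with ordinate $0$, and we define
\[
G_1=\tilde G_1+S_+\alpha,\qquad \gamma_1=\{(x,p,q):x+iq=G_1(p),\ p\in\R\}.
\]

\begin{lemma}\label{lem:light}
There is $c>0$ such that the function $p=\tilde G_1^{-1}$ on $\Lambda'$ has the following properties.
\begin{enumerate}
\item On the part of the channel with $x\le1/2$, $p=O_\varrho(be^{-cx/b})$. On the part with $y\in bI_0$, the $C^{1,1/2}$ norm of $p$ as a function of $y$ is $O(e^{-c/b})$.
\item $b^{-1}\tilde G_1(b\,\cdot)\to G_*$ in $C^{1,1/2}_{loc}(\R\setminus\{0\})$.
\item Outside the channel, for $|x|\ge b$, $p=ax+O_\varrho\big(b\log(\varrho/b)+b\varrho^{1/2}\big)$.
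\end{enumerate}
\end{lemma}
\begin{proof}
(1) By \eqref{eq:ImW}, the harmonic function $\Im\tilde G_1^{-1}$ is $O(b)$ between the walls of the channel. It vanishes on the walls, which lie in a horizontal strip of width $O(b)$. Hence it is $O(be^{-cx/b})$. For $x\le1/2$ the walls are at a distance comparable to $b$ from each other, and we apply Schauder's estimate at scale $b$. On the graph $x=f(y/b)$ we apply it at scale $b^4$, at which this graph is uniformly $C^{1,1/2}$. The resulting powers of $x/b$ and of $1/b$ are absorbed by decreasing $c$. Integrating from the point where $p=0$ gives (1).

(2) By \eqref{eq:G0} and \eqref{eq:sheets}, the domains $b^{-1}D'$ converge to $D_*$. Their sheets converge in $C^{1,1/2}_{loc}$ and are exactly straight near the left tip. By \eqref{eq:ImW}, any limit of $b^{-1}\Im\tilde G_1^{-1}(bz)$ is harmonic in $D_*$, vanishes on $\rd D_*$ and equals $ay+O(1)$. The function $\Im G_*^{-1}$ has the same properties, so the two agree by the maximum principle. The real additive constants agree as well: by (1), the limit of $p/b$ tends to $0$ at the end of the half-strip, and so does $G_*^{-1}$. Schauder's estimate, and reflection at the tip, give (2).

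(3) On these parts of $\Lambda'$ we apply Schauder's estimate at scale $\varrho$ to the error term in \eqref{eq:ImW}, whose boundary values are controlled by \eqref{eq:sheets}. This gives $dp/dx=a+O(b/\varrho+b\varrho^{-1/2})$, with the corresponding H\"older bound. We integrate from $|x|=b$, where $p=O(b)$ by (2).
\end{proof}

\subsubsection{The fixed point}
We now treat the right tip of $\gamma_1$ as we treated the left tip of $\gamma_2$. For $q\in bI_0$, $p$ is a function of $q$ on $\gamma_1$, and we put $\beta^\sharp(q)=\chi_2(q/b)\,p$. The curve
\begin{equation}\label{eq:Lambdasharp}
\{x+ip-S_-\beta^\sharp(q):(x,p,q)\in\gamma_1\}
\end{equation}
has ordinate $(1-\chi_2(q/b))p$. The arc on which $\chi_2(q/b)=1$ lies on the real axis, with endpoints at $1/2+o(1)$. We replace it by the path from its first endpoint to $1$ and back to its last endpoint, and we call the result $\Lambda^\sharp$.

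\begin{lemma}
For small $b$, the map $(\Lambda,\beta)\mapsto(\Lambda^\sharp,\beta^\sharp)$ has a fixed point in $\calX$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:light}(1), $\beta^\sharp$ is exponentially small, so it is admissible. The sign conditions on $\Lambda^\sharp$ hold because $p$ increases along $\gamma_1$ and vanishes at $q=0$. We claim that the displacement $\zeta$ from $\Lambda_*$ to $\Lambda^\sharp$ is $O_\varrho(\omega)$ with a constant $o(1)$.

The two Schwarz integrals contribute $O(b^{1/2})$ to this constant. The ordinate of $\Lambda_*$ obeys the same bounds as $p$ in parts (1) and (3) of Lemma \ref{lem:light}. Hence, on $\{\varrho\ge Mb\}$ with $M$ large, the constant is
\[
O\big(e^{-cM}+M^{-1/2}\log M+b^{1/2}\big).
\]
On $\{\varrho\le 2Mb\}$ it tends to $0$ for fixed $M$, by part (2). This proves the claim, and so $(\Lambda^\sharp,\beta^\sharp)\in\calX$ for small $b$.

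For fixed $b$ the map is continuous. Indeed, along a convergent sequence in $\calX$, the estimates above make the two conformal maps locally equicontinuous up to the boundary. Their limits are identified, first for $\tilde G_2$ and then for $\tilde G_1$, by Lemma \ref{lem:conformal} and the normalizations. The images thus converge locally uniformly, and hence in the compact set $\calX$. The Schauder--Tychonoff theorem gives a fixed point.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pair}]
Let $(\Lambda,\beta)$ be a fixed point. We show that $\gamma_1=\gamma_2$, using the relations
\begin{equation}\label{eq:two}
x+iq-S_+\alpha(p)\in\Lambda',\qquad x+ip-S_-\beta(q)\in\Lambda.
\end{equation}
The first holds on $\gamma_1$ by the definition of $G_1$. By \eqref{eq:Lambda'} it also holds on $\gamma_2$, except possibly on the replaced arc, where $q=q_++\alpha(p)$. Likewise, the second holds on $\gamma_2$, and by \eqref{eq:Lambdasharp} it holds on $\gamma_1$ except possibly on the replaced arc, where $p=\beta(q)$. We cover the curves by three overlapping regions.

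\emph{The left tip: $|p/b-w_*|\le w_*/8$.} By Lemma \ref{lem:light}(2) and the smallness of $\delta_0$, the point $\tilde G_1(p)$ lies on the horizontal part of $\Lambda'$. So $q=q_++\alpha(p)$ on both curves. Then $\beta(q)=0$, and $\Lambda$ has only one point of ordinate $p$. The second relation in \eqref{eq:two} now determines $x$.

\emph{The right tip: $q\in bI_0$ and $G_0(q/b)\ge7/8$.} By \eqref{eq:G0}, the point $\tilde G_2(q)$ lies on the slit of $\Lambda$. So $p=\beta(q)$ on both curves. Then $\alpha(p)=0$, and $\Lambda'$ has only one point of ordinate $q$. The first relation in \eqref{eq:two} determines $x$.

\emph{The three sheets.} Remove the smaller regions obtained by replacing $w_*/8$ and $7/8$ with $w_*/16$ and $15/16$. On each remaining arc of either curve, $x$ is a regular parameter. Let $Y_1$ and $Y_2$ be the functions whose graphs are the corresponding sheets of $\Lambda'$ and $\Lambda$; they are uniformly Lipschitz here. Both curves satisfy
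\[
q=\alpha(p)+Y_1\big(x-\Re S_+\alpha(p)\big),\qquad p=\beta(q)+Y_2\big(x-\Re S_-\beta(q)\big).
\]
This includes what remains of the replaced arcs, where the abscissas are monotone and $Y_1=q_+$ or $Y_2=0$, respectively. For fixed $x$, the first right-hand side is Lipschitz in $p$ with constant $O(b^{1/2})$, and the second is Lipschitz in $q$ with constant $O(b^9)$. So the system has at most one solution $(p,q)$.

Thus $\gamma:=\gamma_1=\gamma_2$. It is a regular $C^{1,1/2}$ curve, parametrized in the three regions by $p$, $q$ and $x$, respectively. Property (1) holds by the definitions of $\gamma_1$ and $\gamma_2$. Property (2) follows from Lemma \ref{lem:conformal} and the gradient estimates above, since the Schwarz integrals are holomorphic at infinity. Finally, $dx<0$ on the middle sheet, and $dx$ can vanish only near the tips. There $|dq/dp|=|\alpha'|\lesssim b^{1/2}$ or $|dp/dq|=|\beta'|\lesssim b^9$, which gives (3).
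\end{proof}

\end{document}
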